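\documentclass[11pt,reqno,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[sc]{mathpazo}
\usepackage[margin=2.9cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,paralist,xspace,microtype}

\setdefaultenum{\upshape (i)}{}{}{}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb C}
\newcommand{\bB}{\mathbb B}
\newcommand{\CP}{\mathbb{C}\mathrm P}
\newcommand{\SU}{\operatorname{\textsl{SU}}}
\newcommand{\SO}{\operatorname{\textsl{SO}}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\pa}{\partial}
\newcommand{\pb}{\bar\partial}
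\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Hol}{Hol}
\newcommand{\ST}{\textsc{st}\xspace}
\newcommand{\SST}{\textsc{sst}\xspace}

\begin{document}

\begin{center}
\LARGE\bfseries A Calabi--Yau theorem for\\ Sasaki manifolds with torsion
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove an existence theorem for strong Sasaki with torsion structures (\SST) with special unitary holonomy. Let \(Z\) be a projective manifold fibred over \(\CP^1\), with \(c_1(Z)\) equal to \(\delta>0\) times the class of a fibre, and let \(N\) be the circle bundle of \(K_Z\). If the log canonical threshold of every fibre exceeds \(\delta/2\), then each K\"ahler class on \(Z\) gives rise to such a structure on \(N\), as a limit of the pluriclosed flow. If some threshold is less than \(\delta/2\), there is no such structure over \(Z\). No symmetry or smallness is assumed.

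In particular, anticanonical pencils on Fano manifolds yield compact, simply connected, irreducible examples in every odd dimension from five onwards, whose only infinitesimal automorphism is the Reeb field. Pencils of quartic surfaces give seven-manifolds with holonomy exactly \(\SU(3)\).
\end{abstract}

\section{Introduction}

Yau's theorem turns the search for Ricci-flat K\"ahler metrics into a question of algebraic geometry. String theory asks for the same in the presence of torsion. In dimension \(2k+1\), the relevant objects are the Sasaki with torsion (\ST) manifolds of Conti and Madsen \cite{CM}: normal almost contact metric manifolds with Killing Reeb field. By work of Friedrich and Ivanov \cite{FI}, these carry a unique compatible connection \(\nabla\) whose torsion is a \(3\)-form \(c\). The Calabi--Yau condition becomes
\begin{equation}\label{eq:main}
dc=0,\qquad \Hol(\nabla)\subseteq 1\times\SU(k).
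\end{equation}
The first equation says that the structure is \emph{strong}, or \SST. The product of a solution with a circle is pluriclosed with vanishing Bismut Ricci form, that is, Bismut--Hermitian--Einstein.

Compact solutions with \(c\neq0\) have proved hard to find. Conti and Madsen obtained flat ones on compact Lie groups. Apostolov, Lahdili and Lee \cite{ALL} gave explicit toric solutions on \(S^2\times S^3\), building on work in supergravity. With Rochon \cite{ALLR}, they then produced solutions on \(\#9(S^2\times S^3)\) by gluing. Both papers use a reduction to a scalar equation on a K\"ahler surface \cite{ABLS}, which is special to dimensions five and six; see also \cite{PR}. Brienza, Fino, Fowdar and Grantcharov \cite{BFFG} describe the structure of compact solutions in dimensions five and seven, and relate \eqref{eq:main} to the pluriclosed flow \cite{ST}. On the other hand, Garcia-Fernandez, Jordan and Streets \cite{GJS} showed that the literal analogue of Yau's theorem is false, so some stability condition is needed. As far as we know, the compact examples of dimension above six in the literature are all locally products of Lie groups, Ricci-flat manifolds and the low-dimensional solutions.

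In this paper we solve \eqref{eq:main} on the canonical circle bundle of a Calabi--Yau fibration \(Z\to\CP^1\) of any dimension. Write \(c_1(Z)\) as \(\delta>0\) times the class of a fibre, and let \(\gamma\) be the least log canonical threshold of a fibre. Theorem~\ref{thm:existence} asserts that if
\[ \gamma>\delta/2, \]
then every K\"ahler class on \(Z\) gives a solution, and the pluriclosed flow converges to one from all \SST initial data over \(Z\). Theorem~\ref{thm:nonexistence} shows that the constant is sharp: there is no solution if \(\gamma<\delta/2\). We do not settle the case of equality. The same inequality governs Hattori's adiabatic K-stability \cite{Hattori}, and for rational elliptic surfaces it is Miranda's stability condition \cite{Miranda}. Here, however, the fibres need not be small.

The hypothesis is easy to check. For instance, it shows that
\begin{equation}\label{eq:hypersurface}
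N=\{(y,x)\in S^3\times\CP^k\colon\, y_0f_0(x)+y_1f_1(x)=0\}
\end{equation}
carries solutions for all \(k\geqslant2\) and general polynomials \(f_0,f_1\) of degree \(k+1\). These manifolds play the role that Calabi--Yau hypersurfaces play in K\"ahler geometry.

The proof has two main steps. Proposition~\ref{prop:MT} is a Moser--Trudinger inequality, valid across arbitrary singular fibres, which shows that the dilaton functional of \cite{GRST} controls the mass of the metric. Proposition~\ref{prop:estimate} turns this weak control into estimates that are uniform in time. Several tools come from Streets' work, in particular from his recent treatment of the flow on K\"ahler manifolds \cite{StreetsK}: the splitting of the potential into a \(1\)-form and a function \cite{StreetsBI}, the weighted measure \cite{StreetsS}, and the use of the Lelong--Jensen formula to obtain Gaussian bounds. On a K\"ahler background the maximum principle bounds the \(1\)-form and the dilaton. In our setting it does not, and we replace it with F.-Y.~Wang's Harnack inequality \cite{Wang} and the Krylov--Tso estimate \cite{Tso}.

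\section{ST structures over Calabi--Yau fibrations}

We first express \eqref{eq:main} as the Euler--Lagrange equation of a functional on a convex set.

\subsection{Basic definitions}

\begin{definition}
A \emph{Calabi--Yau fibration of degree \(\delta>0\)} is a holomorphic surjection \(\pi\colon Z\to\CP^1\) with connected fibres, where \(Z\) is a projective manifold of dimension \(k\geqslant2\) and \(c_1(Z)=\delta\,\pi^*c_1(\mathcal O(1))\) in real cohomology. If \(z\) is a coordinate centred at a point of \(\CP^1\), the \emph{log canonical threshold} of the fibre over that point is the supremum of those \(\gamma'\) for which \(|z\circ\pi|^{-2\gamma'}\) is locally integrable. We write \(\gamma\in(0,1]\) for the least of these thresholds.
\end{definition}

Fix such a fibration. Put \(\sigma=i\pa\pb\log(1+|z|^2)\) and \(\rho=\delta\,\pi^*\sigma\). Then \(\rho\wedge\rho=0\), and there is a volume form \(\mu\) on \(Z\), of total mass one, with Ricci form \(\rho\). It defines a norm on \(K_Z\), whose unit circle bundle is \(N\). The function \(s_0=\log|\cdot|^2\) on \(K_Z\setminus0\) satisfies \(i\pa\pb s_0=\rho\). Dividing \(K_Z\setminus 0\) by a real dilation gives a compact complex manifold \(M\cong S^1\times N\) of dimension \(n=k+1\). We use coordinates \((x,\zeta)\) for the point \(e^\zeta dx^1\wedge\dots\wedge dx^k\). All tensors on \(M\) will be invariant under translation in \(\zeta\), so functions on \(M\) are functions on \(Z\).

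An \ST structure on \(N\) lies \emph{over \(Z\)} if its Reeb field is a constant multiple of the generator of the circle action and it induces the given complex structure on \(Z\). By \cite[Proposition~3.7]{CM}, such a structure amounts to a Hermitian form \(F\) on \(Z\) and a connection with curvature of type \((1,1)\). The connection is the Chern connection of \(e^{-u}\mu\) for some real function \(u\), up to a closed \(1\)-form which does not affect the local geometry. After a homothety, the cylinder over the \ST manifold is therefore given by
\begin{equation}\label{eq:omega}
\omega=F+i\theta\wedge\bar\theta,\qquad \theta=\theta_0+\pa u,\quad\theta_0=\pa s_0 .
\end{equation}
Conversely, every pair \((F,u)\) defines an \ST structure on \(\{s_0+u=0\}\cong N\). The Bismut connection of \(\omega\) is the product of \(\nabla\) and a trivial connection, and the structure is strong if and only if \(\pa\pb\omega=0\) \cite[Proposition~3.1]{CM}. Explicitly, this reads
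\begin{equation}\label{eq:strong}
i\pa\pb F=(\rho+i\pa\pb u)^2 .
\end{equation}

For a \((1,0)\)-form \(b\), write \(Db=i(\pa\bar b-\pb b)\), so that \(D(\pa f)=2i\pa\pb\re f\).

\begin{definition}
Given a K\"ahler form \(\kappa\) on \(Z\), the class \(\cC_\kappa\) consists of the pairs \((F,u)\) with \(F>0\) and
\begin{equation}\label{eq:class}
F+i\pa u\wedge\pb u=\kappa+2u\rho+Da
\end{equation}
for some \((1,0)\)-form \(a\) on \(Z\).
\end{definition}

In terms of \(\hat\omega=\kappa+i\theta_0\wedge\bar\theta_0\), equation \eqref{eq:class} is equivalent to
\[ \omega=\hat\omega+D\alpha,\qquad \alpha=u\theta_0+a. \]
So \(\cC_\kappa\) consists of \SST structures, contains \((\kappa,0)\), and is convex in the variable \(\alpha\).

\begin{lemma}\label{lem:class}
If \((F,u)\) satisfies \eqref{eq:strong}, then \((F,u-\sup u)\in\cC_\kappa\) for some K\"ahler form \(\kappa\).
\end{lemma}
\begin{proof}
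For \(u\leqslant0\), the form \(F+i\pa u\wedge\pb u-2u\rho\) is positive and pluriclosed. On a compact K\"ahler manifold any such form can be written as \(\kappa+Da\) with \(\kappa\) K\"ahler, by the \(\pa\pb\) lemma and \cite{DP}; see \cite[Lemma~2.1]{StreetsK}.
\end{proof}

\begin{remark}
Over any projective manifold \(Z\), equation \eqref{eq:strong} forces \(c_1(Z)^2=0\). If \(-K_Z\) is semi-ample and \(c_1(Z)\neq0\), then \(Z\) fibres over a curve, which is rational by the canonical bundle formula. Our setting is thus the general semi-ample one.
\end{remark}

\subsection{The dilaton functional}

Write \(\omega=ig_{p\bar q}\,dx^p\wedge d\bar x^q\), where the indices now include \(\zeta\), and likewise \(\hat g\) for \(\hat\omega\). Norms and traces refer to \(g\) unless stated otherwise, and norms of tensors are full sums over a unitary frame. We put
\begin{gather*}
T_{pj\bar q}=\pa_pg_{j\bar q}-\pa_jg_{p\bar q},\qquad \tau_j=g^{p\bar q}T_{pj\bar q},\qquad (\pa b)_{pj}=\pa_pb_j-\pa_jb_p,\\
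\dv b=g^{p\bar q}\pa_{\bar q}b_p,\qquad \Delta=\dv\circ\,\pa .
\end{gather*}
The basic quantities are
\[
\ell=\log\frac{F^k}{\mu},\qquad V=\tau+\tfrac12(\pa\ell-\theta_0),\qquad dm=e^{(\ell-u)/2}\mu,\qquad \cD=\int_Zdm .
\]
We call \(\cD\) the \emph{dilaton functional} (cf.\ \cite{GRST}). Since \(g_{\zeta\bar q}=\pa_{\bar q}(s_0+u)\), we have
\begin{equation}\label{eq:Vzeta}
V(\pa_\zeta)=\Delta u+\tr\rho-\tfrac12 .
\end{equation}

Stokes' theorem gives \(\int_M\dv b\;\omega^n=\int_M\langle b,\tau\rangle\,\omega^n\). Taking \(b=\pa\psi\) and \(b=\psi\tau\), with \(\psi\) real, shows that \(\dv\tau\) is real. Hence so is \(\dv V\). Replacing \(b\) by \(e^{-(\ell+u)/2}b\) and using \(\langle b,\theta\rangle=b(\pa_\zeta)\), we get
\begin{equation}\label{eq:parts}
\int\bigl(\dv b-\tfrac12b(\pa_\zeta)\bigr)\,dm=\int\langle b,V\rangle\,dm .
\end{equation}
A variation \(b\) of \(\alpha\) changes \(\ell\) by \(2\re\dv b\) and \(u\) by \(b(\pa_\zeta)\). Therefore
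\begin{equation}\label{eq:variation}
d\cD(b)=\re\int\langle b,V\rangle\,dm .
\end{equation}

\begin{proposition}\label{prop:V}
If \(V=0\), then \(\Hol(\nabla)\subseteq1\times\SU(k)\). Conversely, if the Ricci form of \(\nabla\) vanishes, then \(V=0\).
\end{proposition}
\begin{proof}
The holomorphic volume form \(\Upsilon=e^\zeta d\zeta\wedge dx^1\wedge\dots\wedge dx^k\) on \(K_Z\setminus0\) has \(|\Upsilon|^2\) proportional to \(e^{s_0-\ell}\). In the frame \(\Upsilon/|\Upsilon|\), the Chern connection has connection form \(\frac12(\pb-\pa)(\ell-s_0)\). Passing to the Bismut connection adds \(\bar\tau-\tau\), giving \(\bar V-V\). This proves the first claim.

If the Ricci form vanishes, then \(DV=0\). Contracting with \(\pa_\zeta\) shows that \(V(\pa_\zeta)\) is a constant \(v\), which is real by \eqref{eq:Vzeta}. Then \(2v\rho+D(V-v\theta_0)=0\) on \(Z\), and integrating against \(\kappa^{k-1}\) gives \(v=0\). As \(2\dv V=\tr DV=0\), equation \eqref{eq:parts} with \(b=V\) yields \(V=0\).
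\end{proof}

\begin{remark}
The horizontal part of \(V=0\) says that the Lee form of \(F\) is a multiple of \(d(\ell+u)\). So our solutions are conformally balanced in the sense of \cite{CM}, with dilaton proportional to \(\ell+u\).
\end{remark}

\section{The flow of SST structures}

In view of \eqref{eq:variation}, we consider the gradient flow
\begin{equation}\label{eq:flow}
\pa_t\alpha=V .
\end{equation}
The induced equation \(\pa_t\omega=DV\) is the pluriclosed flow of Streets and Tian \cite{ST}. It has a unique solution on a maximal interval \([0,t_{\max})\), which is therefore invariant, and \(\alpha\) is recovered by integration. By \eqref{eq:Vzeta}, the function \(u=\alpha(\pa_\zeta)\) remains real, so \(\cC_\kappa\) is preserved.

In a unitary frame the flow reads \(\pa_tg_{p\bar q}=-\mathrm{Ric}^{(2)}_{p\bar q}+T_{pj\bar l}\overline{T_{qj\bar l}}\), where \(\mathrm{Ric}^{(2)}\) is the second Chern--Ricci tensor \cite{ST}. With \(\Box=\pa_t-\Delta\), it follows that
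\begin{equation}\label{eq:ul}
\Box u=\tr\rho-\tfrac12,\qquad \Box\ell=|T|^2-\tr\rho .
\end{equation}
For a real function \(\psi\), applying \eqref{eq:parts} to \(\psi V\) and to \(\pa\psi\) gives (cf.\ \cite{StreetsS})
\begin{equation}\label{eq:conj}
\frac d{dt}\int\psi\,dm=\int\bigl(\Box\psi+|V|^2\psi\bigr)\,dm .
\end{equation}
In particular, \(\cD\) is non-decreasing.

\paragraph{A heat equation for 1-forms}
Define \((\mathcal Lb)_j=g^{p\bar q}\pa_{\bar q}(\pa b)_{pj}+\pa_j\dv b\). Using the Chern connection \(\nabla^c\) and a unitary frame, put
\[ X_{pj}=\nabla^c_pb_j,\qquad A_{q\bar p}=\nabla^c_{\bar p}b_q,\qquad Y_{q\bar p}=\overline{T_{pj\bar q}}\,b_j . \]

\begin{lemma}\label{lem:bochner}
If \(\pa_tb=\mathcal Lb+R\), then
\begin{gather}
\Box|b|^2=-|X|^2-|A-Y|^2+2\re\langle R,b\rangle,\label{eq:bochner}\\
\Box\sqrt{\eps+|b|^2}\leqslant|R|+\tfrac12|T|\,|\pa b|\qquad(\eps>0).\label{eq:kato}
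\end{gather}
If \(R_j=-(Db)_{q\bar p}T_{pj\bar q}\), then \(\Box|b|^2\leqslant0\).
\end{lemma}
\begin{proof}
The first identity is as in \cite[Proposition~2.4]{StreetsK}. Expanding the definition gives \((\mathcal Lb)_j=\nabla^c_p\nabla^c_{\bar p}b_j+T_{pj\bar q}A_{q\bar p}\). The curvature term in \(\Delta|b|^2\) cancels against that in \(\pa_tg\), leaving
\[ \Box|b|^2=-|X|^2-|A|^2-|Y|^2+2\re\langle A,Y\rangle+2\re\langle R,b\rangle . \]

Next put \(X'_{pj}=T_{pj\bar q}b_q\). This tensor is skew and \((\pa b)_{pj}=X_{pj}-X_{jp}+X'_{pj}\), so \(|X+X'|^2-|X|^2=\re\langle\pa b,X'\rangle\). Setting \(\mathcal E=|X+X'|^2+|A-Y|^2\), we find
\[ \Box|b|^2\leqslant-\mathcal E+|T||\pa b||b|+2|R||b| . \]
Now \(X+X'\) and \(A-Y\) are the two parts of the Bismut derivative of \(b\). That connection is metric, so \(\bigl|\pa|b|^2\bigr|^2\leqslant2|b|^2\mathcal E\). The chain rule then gives \eqref{eq:kato}.

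For the last claim, \(Db\) has components \(A+A^*\), so \(\langle R,b\rangle=-\langle A+A^*,Y\rangle\). The right hand side of \eqref{eq:bochner} becomes \(-|X|^2-|A^*+Y|^2\).
\end{proof}

\begin{proposition}\label{prop:contraction}
Along the flow, \(\sup|V|\) is non-increasing. If \(\alpha^r\) is a smooth family of solutions, there are \((1,0)\)-forms \(b^r\), equal to \(\pa_r\alpha^r\) at \(t=0\), such that
\[ \pa_r\omega^r=Db^r,\qquad \pa_ru^r=b^r(\pa_\zeta), \]
and \(\sup|b^r|_{g^r}\) is non-increasing in \(t\).
\end{proposition}
\begin{proof}
The linearisation of \eqref{eq:flow} is
\[ \pa_tb_j=(\mathcal Lb)_j-(Db)_{q\bar p}T_{pj\bar q}-i\pa_j\im\dv b . \]
For \(b=\pa_t\alpha=V\) the last term vanishes, and Lemma~\ref{lem:bochner} applies. For \(b=\pa_r\alpha^r\), solve \(\Box\chi=\im\dv b\) with \(\chi(0)=0\), and put \(b^r=b+i\pa\chi\). This removes the last term without changing \(Db\) or \(b(\pa_\zeta)\).
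\end{proof}

Since \(|\pa_\zeta|=1\), it follows that \(\pa_tu\) and \(\pa_ru^r\) are bounded independently of time.

Let \(P_{t_0,t}\) denote the solution operator of \(\Box v=0\) from time \(t_0\) to time \(t\). From \eqref{eq:conj} and the bound on \(V\) we get
\begin{equation}\label{eq:Lp}
\|P_{t_0,t}\psi\|_{L^p(m_t)}\leqslant e^{C(t-t_0)}\|\psi\|_{L^p(m_{t_0})}\qquad(p\geqslant1).
\end{equation}
Wang's argument \cite{Wang} gives a Harnack inequality, in terms of the distance \(d_t\) of \(F_t\).

\begin{lemma}\label{lem:harnack}
For \(p>1\), continuous \(\psi\geqslant0\) and \(x,x'\in Z\),
\[ (P_{t_0,t}\psi)^p(x)\leqslant P_{t_0,t}(\psi^p)(x')\,\exp\frac{C_p\,d_t(x,x')^2}{t-t_0}. \]
\end{lemma}
\begin{proof}
If \(\Box v=0\), then \(b=\pa v\) satisfies \(\pa_tb=\mathcal Lb\) and \(\pa b=0\). So \eqref{eq:kato} gives \(|\pa P_{t',t}w|\leqslant P_{t',t}|\pa w|\) for smooth \(w\). We may assume that \(\psi\) is smooth and positive. Let \(v(t')=P_{t_0,t'}\psi\), let \(x(t')\), \(t'\in[t_0,t]\), be a minimal \(d_t\)-geodesic from \(x'\) to \(x\), and put \(\phi(t')=P_{t',t}(v^p)(x(t'))\). Then
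\[ \phi'\leqslant P_{t',t}\bigl(-p(p-1)v^{p-2}|\pa v|^2+Cp\,|\dot x|\,v^{p-1}|\pa v|\bigr)\leqslant C_p|\dot x|^2\phi, \]
and the result follows by integration.
\end{proof}

\paragraph{The generalised metric}
Put
\[ W=\log\Bigl(\tr_{\hat g}g+\tr\hat g+\sum_j|\hat e_j\lrcorner\,\pa\alpha|^2\Bigr), \]
where \(\hat e_j\) is a \(\hat g\)-unitary frame. We recall the following from \cite[Section~5]{GJS}; see also \cite{JS,StreetsBI}.

\begin{theorem}[Garcia-Fernandez, Jordan, Streets]\label{thm:GJS}
Along the pluriclosed flow:
\begin{compactenum}
\item If \(\beta\) is a local \((2,0)\)-form with \(\pa_{\bar q}\beta_{pj}=T_{pj\bar q}\) and \(\pa_t\beta=\pa\tau\), then the metric \(|U+\xi|^2=|U|^2+|\xi+U\lrcorner\,\beta|^2\) on \(T^{1,0}\oplus\Lambda^{1,0}\) solves Donaldson's heat equation with respect to \(g_t\). Hence \(\Box\log|e|^2\leqslant0\) for any fixed, nowhere zero holomorphic section \(e\) of this bundle or of its exterior powers.
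\item \(\Box W\leqslant C_0\tr\hat g\), where \(C_0\) depends only on \(\hat g\).
\item If \(W\) is bounded on \([0,t_{\max})\), then \(t_{\max}=\infty\) and all derivatives of \(g\) are bounded uniformly in time.
\end{compactenum}
\end{theorem}

The fibration provides sections to which (i) applies. Locally on \(M\) there are holomorphic functions \(y=(y_0,y_1)\), unique up to a constant phase, with \([y_0:y_1]=\pi\) and \(|y|^2=e^{s_0/\delta}\). Define
\begin{gather*}
h=\frac{|dy_0|^2+|dy_1|^2}{|y|^2}=\frac{|\theta_0|^2}{\delta^2}+\frac{\tr\rho}\delta,\\
\beta_j=\pa\alpha+\delta\,\theta_0\wedge\frac{dy_j}{y_j},\qquad
\Pi=e^\ell\sum_{j=0,1}\frac{|y_j|^4}{|y|^4}\det(1+\beta_j\beta_j^*).
\end{gather*}
The polar part of \(\beta_j\) has rank at most two, so the minors of \(\beta_j\) have at most double poles. Thus \(h\) and \(\Pi\) are smooth positive functions on \(Z\). Choosing \(j\) with \(2|y_j|^2\geqslant|y|^2\), we see that
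\begin{equation}\label{eq:Pi}
e^\ell\leqslant4\Pi,\qquad |\pa\alpha|^2\leqslant C(\Pi e^{-\ell}+h^2).
\end{equation}

\begin{lemma}\label{lem:sub}
Each of the functions \(\psi=h,\ \Pi,\ e^{-\ell}\) satisfies \(\Box\log\psi\leqslant C_1\tr\rho\), where \(C_1=1+2/\delta\).
\end{lemma}
\begin{proof}
For \(e^{-\ell}\) this is \eqref{eq:ul}. The inequality \(\Box\log\psi\leqslant0\) is preserved under sums, and \(\Box\log|y|^2=-\tr\rho/\delta\). So the claim for \(h\) follows from Theorem~\ref{thm:GJS}(i) with \(e=dy_j\).

The torsion of \(\hat g\) is
\begin{equation}\label{eq:That}
\hat T_{pj\bar q}=\rho_{p\bar q}(\theta_0)_j-\rho_{j\bar q}(\theta_0)_p .
\end{equation}
Here \(\theta_0\) may be replaced by either of the forms \(\delta\,dy_0/y_0\), \(\delta\,dy_1/y_1\), since the difference and \(\rho\) are both pulled back from a curve. Hence each \(\beta_j\) satisfies the hypothesis of Theorem~\ref{thm:GJS}(i). For the corresponding metric, the section \(y_j^2\,\pa_1\wedge\dots\wedge\pa_n\) has squared norm \(|y_j|^4\det g\,\det(1+\beta_j\beta_j^*)\). As \(\Box(\ell-\log\det g)=-\tr\rho\), the claim for \(\Pi\) holds where \(y_0y_1\neq0\), and then everywhere by continuity.
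\end{proof}

\section{A Moser--Trudinger inequality}

This section makes no use of the flow. From now on \(c\) and \(C\) denote positive constants, which may change from line to line.

\subsection{Gaussian bounds}

The next lemma is a local variant of \cite[Proposition~2.6]{StreetsK}; for closed \(\Theta\), compare \cite{DMV}. Balls, traces and norms in it are Euclidean, and \(\omega_E\) is the Euclidean form.

\begin{lemma}\label{lem:gauss}
Let \(\Theta\geqslant0\) be a smooth pluriclosed \((1,1)\)-form on \(\bB_4\subset\bC^j\) with \(\int\tr\Theta\leqslant\Lambda\), where \(\Lambda\geqslant1\).
\begin{compactenum}
\item If \(\psi\) is real and Lipschitz, has mean zero on \(\bB_1\), and \(i\pa\psi\wedge\pb\psi\leqslant\Theta\), then \(\int_{\bB_1}\exp(c\psi^2/\Lambda)\leqslant C\).
\item Let \(B\geqslant1\). Suppose a smooth real function \(\psi\) and a smooth \((1,0)\)-form \(b\) satisfy
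\[ ib\wedge\bar b\leqslant B^2\Theta,\qquad -\Lambda\omega_E\leqslant i\pa\pb\psi+Db\leqslant\Theta,\qquad\|\psi\|_{L^1}\leqslant B\Lambda. \]
Then \(\|\psi\|_{L^q(\bB_1)}\leqslant C_qB\Lambda\) for all \(q<\infty\). If also \(\tr\Theta\leqslant e^K\) with \(K\geqslant1\), then \(-CB\Lambda K\leqslant\psi\leqslant CB\Lambda\sqrt K\) on \(\bB_1\).
\end{compactenum}
\end{lemma}
\begin{proof}
In case (i), scale so that \(\Lambda=1\), and put \(B=1\), \(b=-\pa\psi/2\). The Poincar\'e inequality bounds \(\|\psi\|_{L^1}\). In both cases let \(\chi=i\pa\pb\psi+Db\); this is zero in case (i).

For \(x\in\bB_1\) and \(r\leqslant2\), let \(\psi_r(x)\) be the mean of \(\psi\) over the sphere of radius \(r\) about \(x\). The divergence theorem gives
\begin{equation}\label{eq:means}
r\pa_r\psi_r(x)=c_jr^{2-2j}\int_{\bB_r(x)}\tr\chi-4\operatorname*{mean}_{|v|=r}\,\re b_{x+v}(v),
\end{equation}
where \(b_{x+v}(v)=\sum_p b_p(x+v)v^p\). The Lelong--Jensen formula for pluriclosed forms \cite{Skoda} states that
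\[ r^{2-2j}\int_{\bB_r(x)}\tr\Theta=\int_{|v|<r}\sum_{p,q}\Theta_{p\bar q}(x+v)\,\frac{v^p\bar v^q}{|v|^{2j}}\,dv . \]
Both sides thus increase with \(r\), and are at most \(C\Lambda\). By Cauchy--Schwarz, the integral of the last term of \eqref{eq:means} against \(dr/r\), over a subinterval of \([e^{-\nu},2]\) with \(\nu\geqslant1\), is at most \(CB\sqrt{\Lambda\nu}\) in modulus. Moreover, \(|\psi_r(x)|\leqslant CB\Lambda\) for some \(r\in[1,2]\). So for \(r=e^{-\nu}\) we obtain
\[ -CB\Lambda\nu\leqslant\psi_r\leqslant CB\Lambda\sqrt\nu, \]
and \(|\psi_r|\leqslant C\sqrt\nu\) in case (i).

Integrating \eqref{eq:means} from \(0\) to \(r\), and then over \(x\), gives
\[ \|\psi-\psi_r\|_{L^1(\bB_1)}\leqslant C\bigl(r^2\|\chi\|_{L^1}+r\|b\|_{L^1}\bigr)\leqslant CB\Lambda r. \]
Hence \(|\psi-\psi_r|\leqslant B\Lambda\) outside a set of measure \(Ce^{-\nu}\). This proves (i) and the \(L^q\) bounds. The first inequality above also holds with sup norms, and taking \(\nu=K\) gives the pointwise bounds.
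\end{proof}

Covering \(M\) by finitely many balls, we may use the lemma for functions on \(Z\) with \(\int\psi\,\mu=0\) and pluriclosed forms \(\Theta\) on \(M\), with \(\hat\omega\) in place of \(\omega_E\). The \(L^1\) hypothesis in (ii) is then automatic, up to a constant. Indeed, take the \(\hat g\)-trace of \(\chi\) and integrate it against the Green potential on \((Z,\kappa)\) of a bounded function; this potential is bounded in \(C^1\).

\subsection{Averaging over the fibres}

For a regular value \(z\) of \(\pi\), let \(\underline u(z)\) be the mean of \(u\) over the fibre \(Z_z\) with respect to \(\kappa^{k-1}\). Constants in this subsection are independent of \((F,u)\in\cC_\kappa\).

\begin{lemma}\label{lem:fibre}
For every \(q<\infty\), we have \(\int_Z\exp\bigl(q\,|u-\underline u\circ\pi|\bigr)\mu\leqslant C_q\).
\end{lemma}
\begin{proof}
The statement is local over \(\CP^1\). By semistable reduction \cite{KKMS}, a finite base change and a modification of the central fibre give a smooth family \(\wt Z\) over a small disc, whose central fibre is reduced with simple normal crossings. The other fibres are unchanged. We denote the new base coordinate again by \(z\), and put \(\nu=\log(1/|z|)\). Fix a K\"ahler form \(\wt\kappa\geqslant\kappa\) on \(\wt Z\); it defines the metric in the rest of the proof.

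We first claim that functions of mean zero on \(Z_z\) satisfy
\begin{equation}\label{eq:poincare}
\|\psi\|^2_{L^2(Z_z)}\leqslant C\nu\,\|d\psi\|^2_{L^2(Z_z)} .
\end{equation}
If not, there are \(z_l\to0\) and functions \(\psi_l\) of mean zero and norm one with \(\nu_l\|d\psi_l\|^2\to0\). The fibres are minimal and have equal volume, so the Michael--Simon inequality \cite{MS} bounds \(\psi_l\) in \(L^{2+\eps}\) for some \(\eps>0\). Away from the singular set of the central fibre, the fibres converge smoothly. Hence a subsequence of \(\psi_l\) converges in \(H^1_{\mathrm{loc}}\) to a constant on each component.

Near a general point where two components meet, \(Z_z\) is the product of the annulus \(x_1x_2=z\) and a polydisc. This annulus is conformally a cylinder of length at most \(\nu\). The means of \(\psi_l\) at its two ends therefore differ by at most \(C\sqrt{\nu_l}\,\|d\psi_l\|\), which tends to zero. As the central fibre is connected, all the constants agree. By the \(L^{2+\eps}\) bound, this constant has mean zero and norm one, which is absurd. This proves \eqref{eq:poincare}.

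On \(Z_z\) we have \(\rho=0\), so \eqref{eq:class} gives \(i\pa u\wedge\pb u\leqslant\Theta\), where \(\Theta=\kappa+Da\). The integral of \(\Theta\) against a closed \((k-2,k-2)\)-form on \(Z_z\) equals that of \(\kappa\). In particular, \(\|du\|_{L^2(Z_z)}\leqslant C\). Let \(\wt u\) be the \(\wt\kappa^{k-1}\)-mean of \(u\) on \(Z_z\), and put \(\psi=|u-\wt u|\). Then \eqref{eq:poincare} gives
\[ \int_{Z_z}\psi\,\wt\kappa^{k-1}\leqslant C\sqrt\nu,\qquad|\wt u-\underline u|\leqslant C\sqrt\nu . \]

Locally on \(\wt Z\) we have \(z=x_1\cdots x_j\), with each \(|x_l|\geqslant|z|\) on \(Z_z\). Solving for the smallest \(x_l\) shows that each \(x\in Z_z\) is the centre of a holomorphic chart \(\bB_{4r}\) of \(Z_z\), with \(r=c|z|\), in which \(\wt\kappa\) is uniformly equivalent to the Euclidean metric. Let \(\varphi\) be a fixed small multiple of \(\log(|\cdot-x|^2+r^2)\), cut off at a fixed scale in \(\wt Z\). Then \(|\varphi|\leqslant C\nu\), the form \(\Phi=\wt\kappa+i\pa\pb\varphi\) is positive, and \(\Phi\geqslant cr^{-2}\wt\kappa\) on the chart. Since \(\int_{Z_z}\Theta\wedge\Phi^{k-2}\leqslant C\), the form \(\Theta\) has bounded mass once the chart is rescaled to \(\bB_4\). With \(\Xi=\sum_{l=0}^{k-2}\Phi^l\wedge\wt\kappa^{k-2-l}\), integration over \(Z_z\) gives
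\begin{align*}
\int\psi\,(\Phi^{k-1}-\wt\kappa^{k-1})&=-\int i\pa\psi\wedge\pb\varphi\wedge\Xi\\
&\leqslant\Bigl(\int\Theta\wedge\Xi\Bigr)^{1/2}\Bigl(\int\varphi\,(\wt\kappa^{k-1}-\Phi^{k-1})\Bigr)^{1/2}\leqslant C\sqrt\nu .
\end{align*}
So the mean of \(\psi\) over \(\bB_r\) is at most \(C\sqrt\nu\). By Lemma~\ref{lem:gauss}(i), that of \(e^{q\psi}\) is at most \(C_qe^{Cq\sqrt\nu}\). Summing over a cover with bounded overlap, we get
\[ \int_{Z_z}e^{q|u-\underline u|}\,\wt\kappa^{k-1}\leqslant C_qe^{Cq\sqrt\nu}. \]

The right hand side is integrable in \(z\). Hence \(\int_{\wt Z}e^{q|u-\underline u|}|dz|^2\,\wt\kappa^k\leqslant C_q\) for every \(q\). Some negative power of \(|dz|\) is integrable, so H\"older's inequality removes the factor \(|dz|^2\). Finally, the pull-back of \(\mu\) is at most \(C\wt\kappa^k\).
\end{proof}

\begin{proposition}\label{prop:MT}
Let \(\lambda=\frac1{2\pi}\int_{\CP^1}\underline u\,\sigma\). Then
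\[ \lambda\geqslant-C,\qquad \int(\tr_{\hat g}g)\,\mu+\Bigl|\int u\,\mu\Bigr|\leqslant C(1+|\lambda|). \]
If \(\gamma>\delta/2\), then moreover \(\int e^{-u}\mu\leqslant Ce^{-c\lambda}\).
\end{proposition}
\begin{proof}
Put \(v=\int_{Z_z}\kappa^{k-1}\). By \eqref{eq:class},
\begin{equation}\label{eq:mass}
\int_Z(F+i\pa u\wedge\pb u)\wedge\kappa^{k-1}=\int_Z\kappa^k+4\pi\delta v\lambda .
\end{equation}
Now \(\tr_{\hat g}g=1+\tr_\kappa(F+i\pa u\wedge\pb u)\), and \(\lambda\) is the mean of \(u\) for the measure \(\rho\wedge\kappa^{k-1}\). So the first claims follow from \eqref{eq:mass} and the Poincar\'e inequality.

We have \(v\,\pa\underline u=\pi_*(\pa u\wedge\kappa^{k-1})\). Cauchy--Schwarz on the fibres gives \(v\,i\pa\underline u\wedge\pb\underline u\leqslant\pi_*(i\pa u\wedge\pb u\wedge\kappa^{k-1})\). As \(\underline u\) is bounded and smooth off a finite set, it lies in \(H^1(\CP^1)\), and
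\begin{equation}\label{eq:energy}
\int i\pa\underline u\wedge\pb\underline u\leqslant4\pi\delta\lambda+C .
\end{equation}

Near each point of \(\CP^1\), the density of \(\pi_*\mu\) is \(O(|z|^{2\gamma'-2})\) for all \(\gamma'<\gamma\). Indeed, on a log resolution we have locally \(z=\prod x_l^{m_l}\), and \(\mu\) is dominated by \(\prod|x_l|^{2a_l}\) times Lebesgue measure, with \((a_l+1)/m_l\geqslant\gamma\). For the latter measure \(\arg z\) is uniform, and \(\log|z|^{-2}\) is a sum of independent exponential variables with rates \((a_l+1)/m_l\). Thus the density lies in \(L^{1/(1-\gamma')}\) for all \(\gamma'<\gamma\). By H\"older's inequality and Lemma~\ref{lem:fibre},
\[ \int_Ze^{-u}\mu\leqslant C\Bigl(\int_{\CP^1}e^{-\underline u/\gamma'}\sigma\Bigr)^{\gamma'}\qquad(0<\gamma'<\gamma). \]
We now apply Onofri's inequality \cite{Onofri},
\[ \log\frac1{2\pi}\int e^w\sigma\leqslant\frac1{2\pi}\int w\,\sigma+\frac1{8\pi}\int i\pa w\wedge\pb w, \]
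to \(w=-\underline u/\gamma'\). With \eqref{eq:energy}, it yields \(\log\int e^{-u}\mu\leqslant C-\bigl(1-\frac\delta{2\gamma'}\bigr)\lambda\). It remains to take \(\delta/2<\gamma'<\gamma\).
\end{proof}

We also need a crude bound on the volume.

\begin{lemma}\label{lem:volume}
If \(u\leqslant S\) with \(S\geqslant1\), then
\[ \int F^k+\int\kappa\wedge F^{k-1}+\int|\pa\alpha|_{\hat g}^2\,\mu\leqslant CS,\qquad \cD^2\leqslant CS\int e^{-u}\mu . \]
\end{lemma}
\begin{proof}
The closed form \(\Omega=\kappa+2S\rho+i\,d(\bar a-a)\) has \((1,1)\)-part at least \(F\), and \((2,0)\)-part \(-i\pa a\). Hence \(\Omega^j\wedge\kappa^{k-j}\geqslant F^j\wedge\kappa^{k-j}\) for each \(j\), and \(\Omega^2\wedge\kappa^{k-2}\geqslant2\,\pa a\wedge\overline{\pa a}\wedge\kappa^{k-2}\). Since \(\rho^2=0\), the integrals of the left hand sides are affine in \(S\). Finally, \(\pa\alpha=\pa u\wedge\theta_0+\pa a\), and \(\pa u\) is controlled by \eqref{eq:mass}. The bound on \(\cD\) follows by Cauchy--Schwarz.
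\end{proof}

\section{A priori estimates}

The aim of this section is the following:

\begin{proposition}\label{prop:estimate}
Consider a maximal solution of \eqref{eq:flow} in \(\cC_\kappa\). If \(\gamma>\delta/2\), or if \(u\) is bounded, then \(u\) and \(W\) are bounded on \(Z\times[0,t_{\max})\).
\end{proposition}

Put \(t_1=\min(1,t_{\max}/2)\) and fix \(t_*\in(t_1,t_{\max})\). Constants may now depend on the solution, but not on \(t_*\). With suprema taken over \(0\leqslant t\leqslant t_*\), define
\begin{gather*}
S=3+\sup|u|,\qquad K=1+\sup W,\qquad H=1+\sup h,\\
B=1+\sup_t\,\inf_b\,\sup_Z|b|,\qquad E=S+K+H+B .
\end{gather*}
The infimum is over those \(b\) for which \(\alpha(t)-b\) is a \(\pa\)-closed \((1,0)\)-form on \(Z\). We shall prove that \(E\leqslant CE^{3/4}\).

A function on \(Z\times[0,t_*]\) will be called \emph{tame} if, for each \(q<\infty\), its \(L^q(\mu)\) norm is at most \(S^{C_q}\) at all times. Sums and products of tame functions are tame.

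\paragraph{Integral bounds}
If \(\gamma>\delta/2\), then Proposition~\ref{prop:MT} and Lemma~\ref{lem:volume} give
\[ \cD(0)^2\leqslant\cD(t)^2\leqslant CSe^{-c\lambda}, \]
so \(\lambda\leqslant C\log S\). This holds trivially if \(u\) is bounded, and we make no further use of either hypothesis. By Proposition~\ref{prop:MT}, the mass of \(\omega+\hat\omega\) and the modulus of the mean of \(u\) are at most
\[ \Lambda=C\log S . \]
As \(i\pa u\wedge\pb u\leqslant2(\omega+\hat\omega)\), Lemma~\ref{lem:gauss}(i) shows that \(e^{|u|}\) is tame. In particular, \(\cD\leqslant S^C\).

\begin{lemma}\label{lem:hyper}
Given \(p>1\) and \(q<\infty\), there are \(C',C\) such that
\[ \|P_{t_0,t}\psi\|_{L^q(\mu)}\leqslant S^C\|\psi\|_{L^p(m_{t_0})} \]
whenever \(\psi\geqslant0\) is continuous, \(t\leqslant t_*\) and \(C'\log S\leqslant t-t_0\leqslant C'\log S+1\).
\end{lemma}
\begin{proof}
Put \(r(x)=\int d_t(x,x')\,\mu(x')\), so that \(d_t(x,x')\leqslant r(x)+r(x')\) and \(i\pa r\wedge\pb r\leqslant C\omega\). Averaging the lengths of segments in finitely many overlapping charts gives
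\[ \int r\,\mu\leqslant C\int(\tr_\kappa F)^{1/2}\mu\leqslant C\sqrt\Lambda. \]
By Lemma~\ref{lem:gauss}(i), \(\int\exp(cr^2/\Lambda)\,\mu\leqslant C\). After decreasing \(c\), H\"older's inequality and Lemma~\ref{lem:volume} give \(\int\exp(cr^2/\Lambda)\,dm\leqslant S^C\). Since \(\cD\geqslant\cD(0)\), Jensen's inequality shows that \(\cD^{-1}\int r^2dm\leqslant C\Lambda\log S\).

Normalise \(\|\psi\|_{L^p(m_{t_0})}=1\). Take logarithms in Lemma~\ref{lem:harnack} and average over \(x'\) with respect to \(dm/\cD\). By Jensen's inequality and \eqref{eq:Lp},
\[ \log P_{t_0,t}\psi(x)\leqslant C(1+t-t_0)+C\,\frac{r(x)^2+\Lambda\log S}{t-t_0}. \]
For \(C'\) large, the coefficient of \(r^2\) is at most \(c/(q\Lambda)\). The other terms are at most \(C\log S\).
\end{proof}

\begin{lemma}\label{lem:tame}
The functions \(h\), \(\Pi\), \(e^{|\ell|}\), \(|\pa\alpha|\) and \(W\) are tame, as are \(dm/\mu\) and its inverse. Over time intervals of length at most one, \(\iint|T|^2dm\,dt\leqslant S^C\).
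\end{lemma}
\begin{proof}
Let \(\psi\) be one of \(h,\Pi,e^{-\ell}\), multiplied by \(e^{-C_1u}\). By Lemma~\ref{lem:sub} and \eqref{eq:ul}, \(\Box\log\psi\leqslant C_1/2\). Hence \(\psi^\eps(t)\leqslant e^{C(t-t_0)}P_{t_0,t}\psi^\eps(t_0)\) for \(0<\eps\leqslant1\). Since \(\tr\hat g\leqslant C(\tr_{\hat g}g)^ke^{-\ell}\), both \(\psi\) and \(e^W\) are bounded by
\begin{equation}\label{eq:crude}
Ce^{C|u|+C|\ell|}\bigl(\tr_{\hat g}g+|\pa\alpha|_{\hat g}\bigr)^C .
\end{equation}
For a small fixed \(\eps\) we have \(e^{2\eps C|\ell|+\ell/2}\leqslant1+e^{3\ell/4}\). So H\"older's inequality and Lemma~\ref{lem:volume} give \(\|\psi^\eps\|_{L^2(m)}\leqslant S^C\) at all times. Lemma~\ref{lem:hyper} now bounds \(\|\psi^\eps\|_{L^q(\mu)}\) by \(S^{C_q}\) for \(t\geqslant C'\log S\). For earlier times, the maximum principle gives \(\psi\leqslant Ce^{Ct}\leqslant S^{C_q}\). Thus \(h,\Pi,e^{-\ell}\) are tame.

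The remaining functions are tame by \eqref{eq:Pi}, by the logarithm of \eqref{eq:crude}, and by the definition of \(dm\). For the last claim, apply \eqref{eq:conj} to \(\ell\) and use \eqref{eq:ul}.
\end{proof}

\paragraph{A barrier}
Suppose that at some time \(\alpha-b\) is a \(\pa\)-closed form on \(Z\). By Hodge theory, \(\alpha=b+\frac12\pa f_\bC+\xi\), with \(f_\bC\) a complex function and \(\xi\) a holomorphic \(1\)-form. Following \cite{StreetsBI}, we extend this splitting to later times by keeping \(\xi\) fixed and solving \(\Box f_\bC=\ell-2\dv\alpha\). With \(f=\re f_\bC\), we then have \(\omega-\hat\omega=i\pa\pb f+Db\) and
\begin{gather}
\Box f=\tr\hat g+\ell-n,\qquad \pa_tf=\ell-2\re\dv b,\label{eq:f}\\
\pa_tb=\mathcal Lb+R,\qquad R_j=g^{p\bar q}\hat T_{pj\bar q}-\tfrac12(\theta_0)_j .\label{eq:b}
\end{gather}
By \eqref{eq:That}, \(|R|\leqslant C(1+h^2)\).

In what follows, \(I=[t-t_1,t]\) is any subinterval of \([0,t_*]\) of length \(t_1\), and \(B_1=B+H^2\).

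\begin{lemma}\label{lem:barrier}
There is a function \(f\) on \(Z\times I\) with \(\Box f=\tr\hat g+\ell-n\) and
\[ \|f\|_{L^q(\mu)}\leqslant S^{C_q}B_1,\qquad -S^CB_1K\leqslant f\leqslant S^CB_1\sqrt K . \]
\end{lemma}
\begin{proof}
At the start of \(I\), choose the splitting with \(|b|\leqslant B\) and \(\int f\mu=0\). By \eqref{eq:bochner} and the maximum principle, \(|b|\leqslant CB_1\) on \(I\). Inserting \eqref{eq:bochner} into \eqref{eq:conj} gives \(\iint|A-Y|^2dm\,dt\leqslant S^CB_1^2\). As \(|Y|\leqslant|T||b|\), Lemma~\ref{lem:tame} yields
\[ \iint|\dv b|^2dm\,dt\leqslant S^CB_1^2. \]
Since \(\mu/dm\) is tame, Cauchy--Schwarz and \eqref{eq:f} give \(\iint|\pa_tf|\,\mu\,dt\leqslant S^CB_1\). This bounds the mean of \(f\) throughout \(I\). Now apply Lemma~\ref{lem:gauss}(ii), with \(\Theta=\omega\), to \(f\) minus its mean.
\end{proof}

The barrier lets us pass from integral to pointwise bounds, at the cost of an arbitrarily small power of \(E\).

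\begin{lemma}\label{lem:ABP}
For each \(\eps>0\) there are \(q,C\) such that any smooth \(w\) on \(Z\times I\) with \(\Box w\leqslant G\) satisfies
\[ \sup_Zw(\cdot,t)\leqslant CE^\eps\sup_I\bigl(\|w\|_{L^q(\mu)}+\|G\|_{L^q(\mu)}\bigr). \]
\end{lemma}
\begin{proof}
Scale so that the last supremum is one. Let \(w_1\) be \(w\) times the affine function of time that increases from \(0\) to \(1\) on \(I\). Then \(\Box w_1\leqslant G_1=|G|+|w|/t_1\). We may assume that \(w_*=\sup w_1\geqslant1\). Adding a constant to the barrier, we have \(0\leqslant f\leqslant L\) with \(L=E^C\). Put \(\eta=w_*/(4L)\) and \(Q=w_1-\eta f\), so that \(\max Q\geqslant3w_*/4\).

Take coordinates on a unit ball in \(Z\), centred at a point where this maximum is attained, and a uniform \(c\leqslant1\) with \(c\,i\pa\pb|x|^2\leqslant\kappa\). The function
\[ v=Q-\max Q+c\eta(1-|x|^2) \]
has maximum \(c\eta\), and is non-positive on the parabolic boundary of \(\bB_1\times I\). Where \(v>0\), we have \(|w|\geqslant w_*/2\). Since \(\tr\kappa\leqslant\tr\hat g\), we also have \(\Box v\leqslant G_1+\eta(n+|\ell|)\).

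On \(Z\), the real coefficient matrix of \(\Delta\) has determinant comparable to \(e^{-2\ell}\). The Krylov--Tso estimate \cite{Tso} involves no other property of the coefficients, and reads
\[ (\max v)^{2k+1}\leqslant C\iint_{\{v>0\}}(\Box v)_+^{2k+1}e^{2\ell}\mu\,dt . \]
For \(q\geqslant8k+4\), the inequalities of H\"older and Chebyshev then give
\[ \min(\eta,1)^{2k+1}\leqslant C\iint_{\{|w|\geqslant w_*/2\}}(G_1+n+|\ell|)^{2k+1}e^{2\ell}\mu\,dt\leqslant S^C(w_*/2)^{-q/2}. \]
As \(\min(\eta,1)\geqslant1/(4L)\), we conclude that \((w_*/2)^{q/2}\leqslant E^C\), with \(C\) independent of \(q\). Now take \(q\) large.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:estimate}]
Fix \(\eps=1/20\) and the corresponding \(q\). Everything is bounded for \(t\leqslant t_1\), so let \(t\in[t_1,t_*]\).

Each of \(w=e^{\pm u},h,\Pi\) is tame and satisfies \(\Box w\leqslant C(1+h)w\). By Lemma~\ref{lem:ABP}, each is at most \(S^CE^\eps\). In particular \(e^S\leqslant S^CE^\eps\), so \(S\leqslant C\log E\). Any fixed power of \(S\) is therefore at most \(CE^\eps\), and
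\begin{equation}\label{eq:Hbound}
H+\sup e^\ell\leqslant CE^{2\eps}.
\end{equation}

Next we bound \(B\). At any time \(t_0\), Hodge theory provides a form \(a'\) on \(Z\) with \(\pa a'=\pa a\) and \(\|a'\|_{H^1}\leqslant C\|\pa a\|_{L^2}\), the norms being those of \(\kappa\). Put \(b=u\theta_0+a'\). By Lemma~\ref{lem:volume} and Sobolev's inequality, \(|b|_{\hat g}\) has norm at most \(S^C\) in \(L^{2k/(k-1)}(\mu)\). Moreover, \(\tr\hat g=\tr_F\kappa+|\theta_0|^2\), so Lemmas~\ref{lem:volume} and~\ref{lem:tame} give \(\int(\tr\hat g)\,e^\ell\mu\leqslant S^C\). Since \(|b|^2\leqslant|b|_{\hat g}^2\tr\hat g\), H\"older's inequality yields
\[ \|b\|_{L^p(m_{t_0})}\leqslant S^C \]
for some \(p>1\) depending only on \(k\).

Take \(t_0=\max(0,t-t_1-C'\log S)\), with \(C'\) as in Lemma~\ref{lem:hyper}, and evolve \(b\) by \eqref{eq:b}. Put \(w=\sqrt{1+|b|^2}-\ell\). In \eqref{eq:kato} we have \(\pa b=\pa\alpha\), and the term \(|T|^2\) of \eqref{eq:ul} absorbs the torsion. So
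\[ \Box w\leqslant G=|R|+|\pa\alpha|^2+\tr\rho, \]
and \(G\) is tame. For \(t'\in I\),
\[ -\ell\leqslant w(t')\leqslant P_{t_0,t'}|w(t_0)|+\int_{t_0}^{t'}P_{t'',t'}G(t'')\,dt'' . \]
The first term has \(L^q(\mu)\) norm at most \(S^C\), by Lemma~\ref{lem:hyper} or, if \(t_0=0\), by the maximum principle. So does the second, by \eqref{eq:Lp} with exponent \(2q\) and Lemma~\ref{lem:tame}. Lemma~\ref{lem:ABP} and \eqref{eq:Hbound} now give \(B\leqslant CE^{2\eps}\), and hence \(B_1\leqslant CE^{4\eps}\).

Finally, let \(f\) be the barrier and put \(w=W-C_0f\). By Theorem~\ref{thm:GJS}(ii), \(\Box w\leqslant C_0(n+|\ell|)\), while \(\|w\|_{L^q(\mu)}\leqslant S^CB_1\). Lemmas~\ref{lem:ABP} and~\ref{lem:barrier} give
\[ K\leqslant S^CB_1\bigl(E^\eps+\sqrt K\bigr)\leqslant CE^{5\eps+1/2}. \]
Altogether \(E\leqslant CE^{3/4}\). So \(E\) is bounded independently of \(t_*\), as required.
\end{proof}

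\begin{corollary}\label{cor:immortal}
For any value of \(\gamma\), solutions of \eqref{eq:flow} exist for all time.
\end{corollary}
\begin{proof}
As \(\pa_tu\) is bounded, \(u\) is bounded if \(t_{\max}<\infty\). Then so is \(W\), contradicting Theorem~\ref{thm:GJS}(iii).
\end{proof}

\section{SST structures with special holonomy}

We can now prove the main results. By Corollary~\ref{cor:immortal} and convexity, any two solutions of \eqref{eq:flow} in \(\cC_\kappa\) are joined by a smooth family of solutions defined for all time, to which Proposition~\ref{prop:contraction} applies.

\paragraph{Non-existence}
The obstruction comes from the fact that every critical point of \(\cD\) is a global maximum.

\begin{theorem}\label{thm:nonexistence}
Let \(Z\to\CP^1\) be a Calabi--Yau fibration of degree \(\delta\), and suppose that \(N\) has an \SST structure over \(Z\) with vanishing Ricci form. Then
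\begin{equation}\label{eq:necessary}
\mu\{|z\circ\pi|\leqslant r\}=O(r^\delta)\qquad(r\to0)
\end{equation}
for a coordinate \(z\) centred at any point of \(\CP^1\). In particular, \(\gamma\geqslant\delta/2\).
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:class} and Proposition~\ref{prop:V}, some class \(\cC_\kappa\) contains a stationary solution \(\alpha^0\). Let \(\cD_*\) be the value of \(\cD\) there. Join it to an arbitrary solution \(\alpha^1\) in \(\cC_\kappa\) by a family \(\alpha^r\). By Proposition~\ref{prop:contraction}, \(u^r\) is bounded uniformly in \(r\) and \(t\). Hence so is \(\cD^r\), by Lemma~\ref{lem:volume}. From \eqref{eq:variation} and \eqref{eq:conj},
\[ |\pa_r\cD^r|^2=\Bigl|\re\int\langle b^r,V\rangle\,dm\Bigr|^2\leqslant C\int|V|^2dm=C\,\pa_t\cD^r . \]
Therefore \((\cD^1(t)-\cD_*)^2\) is integrable over \([0,\infty)\). As \(\cD^1\) is non-decreasing, it follows that \(\cD^1(0)\leqslant\cD_*\). Thus \(\cD\leqslant\cD_*\) on all of \(\cC_\kappa\).

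Now let \(u=w\circ\pi\), where \(w\) is smooth and \(\int i\pa w\wedge\pb w=2\delta\int w\sigma\). Then \(2u\rho-i\pa u\wedge\pb u\) is \(\pa\pb\)-exact, so \((F,u)\in\cC_\kappa\) for every K\"ahler form \(F\in[\kappa]\). By Yau's theorem \cite{Yau}, we can take \(F^k\) proportional to \(e^{-u}\mu\). Then \(\cD^2=\int\kappa^k\int e^{-u}\mu\). Any smooth \(w\) can be normalised as above by adding a constant, so we obtain
\[ \log\int e^{-w}\,\pi_*\mu\leqslant-\frac1{2\pi}\int w\,\sigma+\frac1{4\pi\delta}\int i\pa w\wedge\pb w+C \]
for all smooth \(w\), and by approximation for all Lipschitz \(w\).

Take \(w=\delta\max(\log|z|^2,-\nu)\) on \(|z|\leqslant1\), and \(w=0\) elsewhere. Its mean is bounded and \(\int i\pa w\wedge\pb w=2\pi\delta^2\nu\). Hence
\[ \delta\nu+\log\mu\{|z\circ\pi|^2\leqslant e^{-\nu}\}\leqslant\delta\nu/2+C. \]
This is \eqref{eq:necessary}. It makes \(|z\circ\pi|^{-2\gamma'}\) locally integrable for all \(\gamma'<\delta/2\).
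\end{proof}

\paragraph{Existence}
On the other side of the threshold, the flow converges.

\begin{theorem}\label{thm:existence}
Let \(Z\to\CP^1\) be a Calabi--Yau fibration of degree \(\delta\) and dimension \(k\), with \(\gamma>\delta/2\). For every K\"ahler form \(\kappa\) on \(Z\), the class \(\cC_\kappa\) contains an \SST structure on \(N\) with \(\Hol(\nabla)\subseteq1\times\SU(k)\). Moreover, the flow \eqref{eq:flow} starting from any element of \(\cC_\kappa\) converges smoothly to such a structure.

In particular, \(M\cong S^1\times N\) admits non-K\"ahler Bismut--Hermitian--Einstein metrics.
\end{theorem}
\begin{proof}
By Proposition~\ref{prop:estimate} and Theorem~\ref{thm:GJS}(iii), the metrics \(\omega(t)\) are uniformly equivalent and bounded in \(C^\infty\). By \eqref{eq:omega}, the functions \(u(t)\) are bounded in \(C^\infty\) too. As \(\cD\) is bounded, \(\iint|V|^2dm\,dt<\infty\). Hence, along some sequence \(t_j\to\infty\), we have smooth convergence to a limit \((\omega_\infty,u_\infty)\) with \(V=0\).

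The operator \(D\) on smooth forms on \(Z\) has closed range, by Hodge theory. So the limit lies in \(\cC_\kappa\), and it has the required holonomy by Proposition~\ref{prop:V}. Its torsion is non-zero because \(d\theta\neq0\).

By the open mapping theorem, we can write \(\omega(t_j)=\omega_\infty+D\alpha_j\), with \(\alpha_j(\pa_\zeta)=u(t_j)-u_\infty\) and \(\alpha_j\to0\) smoothly. Apply Proposition~\ref{prop:contraction} to the solutions starting from \(\omega_\infty+rD\alpha_j\) at time \(t_j\). For all \(t\geqslant t_j\), we get
\[ \omega(t)-\omega_\infty=D\int_0^1b^r\,dr,\qquad|b^r|_{g^r}\leqslant\eps_j,\qquad|u^r-u_\infty|\leqslant\eps_j, \]
where \(\eps_j\to0\). The masses of the \(\omega^r\) are bounded, by Proposition~\ref{prop:MT}, so \(\|b^r\|_{L^2(\hat g)}\leqslant C\eps_j\). Thus the whole flow converges to the limit as a current. By the uniform bounds, it converges smoothly.
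\end{proof}

\begin{corollary}\label{cor:fano}
Let \(X\) be a Fano manifold of dimension \(k\geqslant2\). Consider an anticanonical pencil spanned by two smooth transverse divisors, all of whose members have log canonical threshold greater than \(1/2\). Let \(Z\) be the blow-up of its base locus. Then \(N\) is simply connected and carries solutions of \eqref{eq:main}. If \(-K_X\) is very ample, this applies to a general pencil.
\end{corollary}
\begin{proof}
The pencil defines a Calabi--Yau fibration of degree one. Its members are smooth along the base locus, so their thresholds in \(X\) and in \(Z\) agree. The manifold \(Z\) is simply connected, and \(K_Z\) has degree \(-1\) on an exceptional line; hence \(N\) is simply connected. In a Lefschetz pencil all singularities are ordinary double points, so \(\gamma=1\).
\end{proof}

We end with some examples.

\begin{example}
Let \(Z\) be a relatively minimal rational elliptic surface with a section. Then \(\delta=1\) and \(N\cong\#9(S^2\times S^3)\). The thresholds of Kodaira's fibres are
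\[
\begin{array}{cccccccc}
I_j&II&III&IV&I_j^*&IV^*&III^*&II^*\\ \hline
1&5/6&3/4&2/3&1/2&1/3&1/4&1/6
\end{array}
\]
So every class \(\cC_\kappa\) contains a solution if all fibres are reduced. There is no solution if a fibre has type \(IV^*\), \(III^*\) or \(II^*\). Nor is there one for \(I_j^*\) with \(j\geqslant1\): where two double components meet, the measure in \eqref{eq:necessary} has order \(r\log(1/r)\). This leaves undecided only those surfaces whose non-reduced fibres have type \(I_0^*\).
\end{example}

\begin{example}
A general pencil on \(X=\CP^k\) gives the manifold \eqref{eq:hypersurface}. Here \(Z\) is a hypersurface of bidegree \((1,k+1)\) in \(\CP^1\times\CP^k\), and depends on \(2\binom{2k+1}k-4-k(k+2)\) complex moduli. A holomorphic vector field on \(Z\) would descend to \(\CP^k\) and preserve the pencil, so there is none. The infinitesimal automorphisms of the \SST structure are therefore the multiples of the Reeb field.

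By the Lefschetz theorems and the Gysin sequence, the Poincar\'e polynomial of \(N\) is
\[ (1+t^3)(1+t^2+\dots+t^{2k-2})+b\,(t^k+t^{k+1}), \]
where \(b>0\) is the dimension of the primitive middle cohomology of the base locus. It follows that \(N\) is not a product. This is clear for \(k=2\), when \(b_2=9\). For \(k\geqslant3\), the space \(H^2(N)\) is spanned by a class with non-zero \((k-1)\)st power. One factor would then be a homology \(3\)-sphere, but \(1+t^3\) does not divide the polynomial. So the metrics are irreducible. As \(b_2\neq0\), the manifold is not a Lie group, and \(\nabla\) is not flat \cite[Section~4]{BFFG}.
\end{example}

\begin{example}
For \(k=3\), the previous example has \(\Hol(\nabla)=\SU(3)\). Let \(\mathsf h\) and \(\mathsf f\) be the hyperplane and fibre classes, which form a basis of \(H^2(Z,\mathbb Z)\). Then \(\mathsf h^3=1\), \(\mathsf h^2\mathsf f=4\), \(\mathsf f^2=0\), and adjunction gives
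\[ c_1=\mathsf f,\qquad c_2=6\mathsf h^2+4\mathsf h\mathsf f,\qquad c_3=-60 . \]
A proper connected subgroup of \(\SU(3)\) is either conjugate to \(\SO(3)\) or preserves a line.

In the first case there is a parallel complex quadratic form on the horizontal bundle, unique up to scale. It descends to an isomorphism \(TZ\cong T^*Z\otimes L\) for some line bundle \(L\). Then \(2\mathsf f=3c_1(L)\), which is impossible.

In the second case the parallel line subbundles form a finite union of projective spaces, on which the Reeb flow has a fixed point. So \(TZ\) has a line subbundle \(L\), and \(c_3(TZ\otimes L^{-1})=0\). For \(c_1(L)=x\mathsf h+y\mathsf f\), this reads
\[ 12y(x^2+2)=-x^3+4x^2-22x-60 . \]
Hence \(x=2e\) is even, and \(6y=2-e-(10e+17)/(2e^2+1)\). So \(2e^2+1\) divides \(10e+17\), and therefore also
\[ 2(17-10e)(17+10e)+100(2e^2+1)=678=2\cdot3\cdot113. \]
Together these conditions leave only \(e=0\) and \(e=1\). These give \(6y=-15\) and \(6y=-8\), both impossible.
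\end{example}

\end{document}
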